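\documentclass[a4paper,11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate}
\usepackage[colorlinks=true, allcolors=blue]{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\vep}{\varepsilon}
\newcommand{\supp}{\operatorname{supp}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\diag}{\operatorname{diag}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}
\allowdisplaybreaks

\begin{document}

\title[The biharmonic Alt--Caffarelli problem]{Optimal regularity and the critical dimension for the biharmonic Alt--Caffarelli problem}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that minimizers of $\int(\Delta u)^2+|\{u>0\}|$ are $C^{2,1}$ and have smooth free boundaries in dimensions $n\leq4$.
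In every dimension $n\geq5$ they may fail to be $C^{1,1}$, and the sharp modulus of continuity of the gradient is $r\sqrt{\log(1/r)}$.
The proofs rest on a stability estimate for the surface measure carried by the free boundary.
\end{abstract}

\maketitle

\section{Introduction}

Energies penalized by the volume of the positivity set have been a central topic in free boundary theory since the work of
H.~W.~Alt and L.~A.~Caffarelli in 1981, see \cite{AC}.
The fourth order version, in which the Dirichlet integral is replaced by a bending energy, was introduced by
S.~Dipierro, A.~Karakhanyan and E.~Valdinoci \cite{DKV1,DKV2}.
They proved that the Laplacian of a minimizer $u$ is locally in BMO, so that $\nabla u$ is Log-Lipschitz.
They also singled out the main difficulty, namely the free boundary points where $\nabla u=0$.
Scaling suggests that $u$ grows quadratically at such points, and \cite{DKV2} shows that either this is so or the free boundary
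is close to the zero set of a quadratic polynomial.
In the plane, for positive boundary data, M.~M\"uller proved that such points do not occur \cite{Muller1}
and that minimizers are $C^{2,1}$ \cite{Muller2}.
For a related functional, with $\{u\neq0\}$ in place of $\{u>0\}$, see \cite{GM}.

To the best of our knowledge, two basic questions have remained open in all dimensions $n\geq3$:
whether minimizers are $C^{1,1}$, and whether their free boundaries are smooth.
We answer both in every dimension. The answers are positive exactly when $n\leq4$.

Let $\Omega$ be a smooth, bounded domain of $\R^n$, $n\geq2$, and let $u_0\in H^2(\Omega)$.
By a \emph{minimizer} we mean a solution of
\begin{equation}\tag{P}\label{eq:P}
\min\bigg\{J(u)=\int_\Omega(\Delta u)^2\,dx+|\{u>0\}|\;:\;u-u_0\in H^2(\Omega)\cap H^1_0(\Omega)\bigg\}.
\end{equation}
This is the problem with Navier boundary conditions considered in \cite{DKV2,Muller1}.
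We impose no sign condition on $u_0$, and we write $\Gamma=\{x\in\Omega:u(x)=0\}$.
Our first theorem gives the regularity.

\begin{thm}\label{thm:main}
Let $u\not\equiv0$ be a minimizer.
\begin{enumerate}[$(i)$]
\item If $n\leq4$ then $\nabla u\neq0$ on $\Gamma$, the set $\Gamma$ is a $C^\infty$ hypersurface (possibly empty),
and $u$ is $C^\infty$ up to $\Gamma$ from each side. Moreover, $u\in C^{2,1}_{\rm loc}(\Omega)$, and $u$ is not $C^3$ near any point of $\Gamma$.
\item In any dimension, for each compact set $F\subset\Omega$ there is $C>0$ such that
$$|\nabla u(x)-\nabla u(y)|\leq C|x-y|\sqrt{\log\frac{1}{|x-y|}}\qquad\hbox{for}~x,y\in F,~0<|x-y|\leq\tfrac12.$$
\end{enumerate}
\end{thm}

Neither the restriction on the dimension in $(i)$ nor the modulus in $(ii)$ can be improved.

\begin{thm}[Singular minimizers]\label{thm:example}
Let $n\geq5$ and $\Omega=B_1$. There is a harmonic polynomial $u_0$ of degree two for which \eqref{eq:P} has a unique minimizer $u$.
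It satisfies $u(0)=0$, $\nabla u(0)=0$ and, as $x\to0$,
$$|\nabla u(x)|\approx|x|\sqrt{\log\frac1{|x|}},\qquad\Delta u(x)\approx\sqrt{\log\frac1{|x|}}.$$
The set $\Gamma$ lies between two double cones with vertex at the origin, and $\{u<0\}$ has two components, whose closures meet only at the origin.
\end{thm}

In particular, quadratic growth fails for $n\geq5$.

The problem is a transmission problem in disguise. Wherever $\nabla u\neq0$, the function $v=-\Delta u$ satisfies
\begin{equation}\label{eq:EL}
\Delta v=\frac{1}{2|\nabla u|}\,dH^{n-1}\big|_\Gamma.
\end{equation}
For a fixed $C^{1,\alpha}$ interface, equations of this form were studied by L.~A.~Caffarelli, M.~Soria-Carro and P.~R.~Stinga \cite{CSS}.
Here the interface is unknown and the density may be unbounded.
The function $\Delta u$ is superharmonic, and we always identify it with its lower semicontinuous superharmonic representative.
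For minimizers it is positive unless $u$ is harmonic. Thus Theorem \ref{thm:main}$(i)$ reduces to a pointwise statement
about local minimizers (Definition \ref{def:local}).

\begin{thm}[Critical points on the zero set]\label{thm:point}
Let $n\leq4$ and let $u$ be a local minimizer. If $u(x_0)=0$ and $\nabla u(x_0)=0$ then $\Delta u(x_0)\leq0$.
\end{thm}

Our main tool is a stability estimate, Theorem \ref{thm:stability}, which follows the idea of \cite[Section 4]{CSS}.
Measures carried by two nearby interfaces are mutually singular and cannot be compared directly.
In \cite{CSS} both are spread over layers that are much wider than the distance between the interfaces.
The two widths are slightly different, so that the comparison becomes an inclusion of sets, and the estimate is then used at every scale.
There the spreading comes from the mean value property and the model is a hyperplane.
For us it comes from minimality, which bounds the measure $-\Delta^2u$ by the volume of a layer $\{-t<u\leq0\}$, and the model is a quadric.

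The outcome is that, once the Hessian of $u$ has size $\tau$ at some scale, it changes by at most $C/\tau$ at the next dyadic scale.
This gives the square root in Theorem \ref{thm:main}$(ii)$. It also shows that near a singular point $u$ is close to
one quadratic polynomial over a very long range of scales. In $\R^4$ a logarithmic cutoff over this range lowers the energy.
For $n\geq5$ the Hardy--Rellich inequality prevents this, and a singular solution turns out to be minimizing.

Several other ideas come from the literature.
Reading bounds for $D^2u$ from the sign of the Hessian of the biharmonic fundamental solution goes back to J.~Frehse \cite{Frehse},
and is also used in \cite{Muller1}. For the unstable obstacle problem $\Delta u=-\chi_{\{u>0\}}$, R.~Monneau and G.~S.~Weiss \cite{MW}
excluded singularities of planar minimizers by a second variation argument. For that same equation, singular solutions were constructed by symmetry and
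a fixed point theorem in \cite{AW}, and the slow drift of the quadratic part across scales was analyzed in \cite{ASW}.

Section \ref{Section:basic} contains the basic estimates for local minimizers.
Section \ref{Section:model} treats the model case of almost quadratic functions.
The stability result is in Section \ref{Section:stability}.
We prove Theorems \ref{thm:point}, \ref{thm:main} and \ref{thm:example} in Sections \ref{Section:point}, \ref{Section:main}
and \ref{Section:example}, in that order. Two standard estimates are recalled in the appendix.

\medskip

\noindent\textbf{Notation.} We write $X\approx Y$ when $X/Y$ is bounded above and below by positive constants.
For $x\neq0$ we set $\hat x=x/|x|$. For a symmetric matrix $A$, $|A|$ is its Frobenius norm and
$\lambda_1\geq\cdots\geq\lambda_n$ are its eigenvalues.

\section{Local minimizers and their Hessians at a given scale}\label{Section:basic}

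\begin{defn}[Local minimizer]\label{def:local}
A function $u\in H^2_{\rm loc}(\Omega)$ is a local minimizer if, for every $\varphi\in C_c^\infty(\Omega)$,
\begin{equation}\label{eq:local}
2\int\Delta u\,\Delta\varphi\,dx+\int(\Delta\varphi)^2\,dx+\int\big(\chi_{\{u+\varphi>0\}}-\chi_{\{u>0\}}\big)\,dx\geq0.
\end{equation}
\end{defn}

Minimizers are local minimizers. The class is invariant under rigid motions and under $u\mapsto u_r=r^{-2}u(r\,\cdot)$.

\begin{lem}\label{lem:basic}
Let $u$ be a local minimizer in $\Omega$.
\begin{enumerate}[$(i)$]
\item $\mu=-\Delta^2u$ is a nonnegative measure. For $0\leq\psi\in C_c^\infty(\Omega)$ and $t>0$,
\begin{equation}\label{eq:layers}
|\{0<u\leq t\psi\}|-t^2\|\Delta\psi\|_{L^2}^2\leq2t\int\psi\,d\mu\leq|\{-t\psi<u\leq0\}|+t^2\|\Delta\psi\|_{L^2}^2.
\end{equation}
\item If $B_{2r}(x)\subset\Omega$ then $\mu(B_r(x))\leq C(n)r^{n-2}$.
\item The function $(x,s)\mapsto u(x)$ is a local minimizer in $\Omega\times\R$.
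\end{enumerate}
\end{lem}

\begin{proof}
The two inequalities in \eqref{eq:layers} are \eqref{eq:local} with $\varphi=-t\psi$ and $\varphi=t\psi$, where $\mu$ is at first a distribution.
Dividing the first one by $t$ and letting $t\to0$ gives $\mu\geq0$.
For $(ii)$, use the second one with $t=r^2$ and a standard cutoff.
For $(iii)$, apply \eqref{eq:local} to $\varphi(\cdot,s)$ and integrate in $s$.
The term $\int\Delta u\,\partial_s^2\varphi$ vanishes, and $\|\Delta_x\varphi\|_{L^2}\leq\|\Delta_{x,s}\varphi\|_{L^2}$ by Plancherel's theorem.
\end{proof}

By $(iii)$ we may assume that $n\geq4$. Let $N(x)=c_n|x|^{2-n}$ be the Newtonian kernel, so that $-\Delta N=\delta_0$.
Let $E$ be a radial function with $\nabla E(x)=\frac12N(x)x$. Then $\Delta E=N$ and
\begin{equation}\label{eq:K}
K(x):=D^2E(x)=\tfrac12N(x)\big(I-(n-2)\,\hat x\otimes\hat x\big).
\end{equation}

From here to the end of Section \ref{Section:point}, $u$ is a local minimizer in $B_8$, and $\mu$ denotes the restriction of $-\Delta^2u$ to $B_2$.
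Constants may depend on $n$ and $\|u\|_{L^1(B_2)}$. Lemma \ref{lem:basic}$(ii)$ gives
$$\Theta(x,r):=r^{2-n}\mu(B_r(x))\leq C\qquad\hbox{for all}~x\in\R^n,~r>0.$$
We have $u=E*\mu+h$, where $h$ is biharmonic in $B_2$ and $\|h\|_{C^3(B_{3/2})}\leq C$.
In particular, $\Delta u=N*\mu+\Delta h$ at every point of $B_2$. Define
$$M(x,r)=\int_{|y-x|\geq r}N(x-y)\,d\mu(y),\qquad A(x,r)=D^2h(x)+\int_{|y-x|\geq r}K(x-y)\,d\mu(y).$$
The matrix $A(x,r)$ plays the role of the Hessian of $u$ at scale $r$. The errors are measured by
$$\eta_0(x,r)=r+r\int_r^\infty\Theta(x,t)\,\frac{dt}{t^2},\qquad
\eta(x,r)=\eta_0(x,r)+\sup_{y\in B_{2r}(x),~t\leq4r}\Theta(y,t).$$

\begin{lem}[Quadratic approximation]\label{lem:approx}
We have $u\in C^1(B_2)$. Let $x\in B_1$, $0<r\leq1/4$ and $|z-x|\leq r$. Then
\begin{enumerate}[$(i)$]
\item $|\nabla u(z)-\nabla u(x)-A(x,r)(z-x)|\leq C\eta(x,r)\,r$;
\item $r^{-n}\int_{B_r(x)}|D^2u-A(x,r)|\leq C\eta_0(x,r)$;
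\item $|A(z,t)-A(x,r)|\leq C\eta(x,r)\log(2r/t)$ for $0<t\leq r$.
\end{enumerate}
\end{lem}

\begin{proof}
Since $\int_{B_t(z)}|z-y|^{3-n}\,d\mu(y)\leq Ct$ uniformly in $z$, the function $\nabla E*\mu$ is continuous.
Write $\mu=\mu_1+\mu_2$, where $\mu_1$ is the restriction to $B_{2r}(x)$. Note that $\Theta(x,2r)\leq C\eta_0(x,r)$.
For $y\notin B_{2r}(x)$ we have $|K(z-y)-K(x-y)|\leq Cr|x-y|^{1-n}$. Hence
$$|D^2(h+E*\mu_2)-A(x,r)|\leq C\eta_0(x,r)\qquad\hbox{in}~\overline{B_r(x)}.$$
The contribution of $\mu_1$ to $(ii)$ is controlled by $\int_{B_r(x)}|K*\mu_1|\leq Cr^2\mu(B_{2r}(x))$.
Summing over dyadic annuli around $z$, we also get
$$|\nabla E*\mu_1(z)|\leq C\eta(x,r)\,r,\qquad\int_{|y-z|\geq t}|K(z-y)|\,d\mu_1(y)\leq C\eta(x,r)\log(2r/t).$$
These give $(i)$ and $(iii)$.
\end{proof}

The same computation for the kernel $N$, using only $\Theta\leq C$ and the monotonicity of $M$ in the radius, yields
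\begin{equation}\label{eq:Mslow}
M(y,t)\geq M(x,r)-C-C\log^+(t/r)\qquad\hbox{for}~|y-x|\leq4r,~t>0.
\end{equation}
As $u$ is continuous, letting $t\to0$ in \eqref{eq:layers} shows that $u=0$ on $\supp\mu$.
Near a zero of $u$ where $\nabla u\neq0$, both layers in \eqref{eq:layers} have volume
$t\int_\Gamma\psi|\nabla u|^{-1}dH^{n-1}+o(t)$, and \eqref{eq:EL} follows.

Finally, \eqref{eq:K} gives $K\leq\frac12NI$, $\tr K=N$ and $|K|\leq CN$. Therefore, for $x\in B_1$, $A=A(x,r)$ and $M=M(x,r)$,
\begin{equation}\label{eq:eigen}
|\tr A-M|\leq C,\quad|A|\leq C(1+M),\quad\lambda_1\leq\frac M2+C,\quad\lambda_2\geq\frac{M}{2(n-1)}-C.
\end{equation}
The last inequality follows from the first and the third. Thus a large Hessian always has \emph{two} large positive eigenvalues.

\section{Almost quadratic functions}\label{Section:model}

Here we compute volumes of sublevel sets in the model situation.

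\begin{lem}\label{lem:slices}
Let $k\in\{2,3\}$, $\lambda_1\geq\cdots\geq\lambda_k>0$ and $\kappa=(\lambda_1\cdots\lambda_k)^{-1/2}$.
Let $f\in C^2(\R^k)$ satisfy $|D^2f-\diag(\lambda_1,\ldots,\lambda_k)|\leq\delta\leq\lambda_k/10$. Set
$$w=\min f,\qquad V(t)=|\{f\leq t\}|,\qquad S(s)=V(s)+V(-s)-2V(0)\quad\hbox{for}~s>0.$$
The following hold with absolute constants.
\begin{enumerate}[$(i)$]
\item If $k=2$ then $V$ is Lipschitz with constant $C\kappa$, and
$$S(s)\geq2\pi\kappa(s-|w|)^+-C\kappa\frac{\delta}{\lambda_2}\frac{s^2}{s+|w|}.$$
\item If $k=3$ then $S\geq0$. If in addition $w\leq0$, then $S(s)\geq c\kappa s^2(s+|w|)^{-1/2}$.
\end{enumerate}
\end{lem}

\begin{proof}
After a linear change of variables, we may assume that $\lambda_i=1$ for all $i$, with $\delta/\lambda_k$ in place of $\delta$.
Use polar coordinates $(\rho,\omega)$ around the minimum point of $f$.
The quantities $f_{\rho\rho}$, $f_\rho/\rho$ and $2(f-w)/\rho^2$ all lie in $[1-\delta,1+\delta]$.
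For $t>w$, let $\rho=\rho(t,\omega)$ solve $f=t$. Then $V=\frac1k\int\rho^k\,d\omega$, and so
$$V'(t)=\int_{\mathbb S^{k-1}}\frac{\rho^{k-1}}{f_\rho}\,d\omega,\qquad
V''(t)=\int_{\mathbb S^{k-1}}\frac{\rho^{k-2}}{f_\rho^2}\Big(k-1-\frac{\rho f_{\rho\rho}}{f_\rho}\Big)\,d\omega.$$

If $k=3$ then $V'(w+)=0$ and $V''(t)\geq c(t-w)^{-1/2}$ for $t>w$. Hence $V$ is convex on $\R$, and $(ii)$ follows from
$S(s)=\int_{-s}^s(s-|t|)V''(t)\,dt$.

If $k=2$, let $V_0(t)=2\pi(t-w)^+$, whose second difference is $2\pi(s-|w|)^+$.
The function $V-V_0$ is Lipschitz with constant $C\delta$ and vanishes for $t\leq w$.
For $t>w$, its second derivative is bounded by $C\delta/(t-w)$.
So its second difference is $O(\delta s)$ if $|w|\leq2s$, zero if $w>2s$, and $O(\delta s^2/|w|)$ if $w<-2s$.
\end{proof}

\begin{cor}\label{cor:layer}
Let $U\in C^2(\R^n)$, and suppose that its Hessian in $(z_1,z_2)$ is everywhere within $\lambda_2/10$ of $\diag(\lambda_1,\lambda_2)$,
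where $\lambda_1\geq\lambda_2>0$. If $g$ is a measurable function independent of $z_1,z_2$ then, for $R,s>0$,
$$|\{z\in B_R:|U(z)-g(z)|\leq s\}|\leq C(n)R^{n-2}s/\lambda_2.$$
\end{cor}

\begin{proof}
Apply the Lipschitz bound of Lemma \ref{lem:slices}$(i)$ on each plane parallel to the $(z_1,z_2)$-plane.
\end{proof}

\section{The stability result}\label{Section:stability}

If $p$ is a quadratic polynomial with $\lambda_2\geq\tau$, then the measure $|\nabla p|^{-1}dH^{n-1}|_{\{p=0\}}$ has mass at most $C/\tau$ in $B_1$.
We now transfer this bound to any local minimizer that is uniformly close to $p$.

\begin{thm}[Stability]\label{thm:stability}
Let $v$ be a local minimizer in $B_2$. Let $p$ be a polynomial of degree two such that $D^2p$ has two eigenvalues larger than or equal to $\tau>0$.
If $|v-p|\leq\eta$ in $B_2$, with $\eta>0$, then
$$(-\Delta^2v)(B_1)\leq C(n)\Big(\frac1\tau+\sqrt{\frac\eta\tau}\Big).$$
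\end{thm}

\begin{proof}
Take $\psi\in C_c^\infty(B_2)$ with $0\leq\psi\leq1$ and $\psi=1$ in $B_1$.
A layer of width $t$ for $v$ is contained in a layer of width $t+2\eta$ for $p$:
$$\{-t\psi<v\leq0\}\subset B_2\cap\{-t-\eta\leq p\leq\eta\}.$$
By \eqref{eq:layers} and Corollary \ref{cor:layer},
$$2t\,(-\Delta^2v)(B_1)\leq C\frac{t+\eta}{\tau}+Ct^2.$$
Choose $t=\sqrt{\eta/\tau}$.
\end{proof}

The error $\eta$ is itself controlled by $\mu$, and it enters Theorem \ref{thm:stability} with the power $1/2$.
Hence it can be absorbed.

\begin{prop}\label{prop:eta}
For $x\in B_{1/2}$ and $0<r\leq1/4$,
$$\eta(x,r)\leq\frac{C}{1+M(x,r)}.$$
\end{prop}

\begin{proof}
For $j\geq1$, $x\in\R^n$ and $r>0$, let
$$W_j(x,r)=\max\Big\{1,\min\Big\{j,~M(x,r),~\Big(\frac{(1-|x|)^+}{r}\Big)^{1/2}\Big\}\Big\},\qquad
\Sigma_j=\sup_{x,r}\Theta(x,r)W_j(x,r).$$
Then $\Sigma_j\leq Cj<\infty$. We claim that $\Sigma_j$ is bounded independently of $j$.

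Suppose that $\tau=W_j(x,r)\geq\tau_0$, where $\tau_0$ is a large constant. Then $r\leq(1-|x|)/\tau^2$. We have
\begin{equation}\label{eq:Wslow}
W_j(y,t)\geq c\,\tau\min\{1,(r/t)^{1/2}\}\qquad\hbox{for}~|y-x|\leq4r,~t>0.
\end{equation}
Indeed, this is trivial for $t\geq\tau^2r$. For $t<\tau^2r$ it holds because $M(y,t)\geq\tau/2$ by \eqref{eq:Mslow},
and $1-|y|\geq(1-|x|)/2$. Inserting $\Theta\leq\Sigma_j/W_j$ and \eqref{eq:Wslow} into the definition of $\eta$, we obtain
\begin{equation}\label{eq:etaSigma}
\eta(x,r)+\eta(x,2r)\leq C(1+\Sigma_j)/\tau.
\end{equation}
Let $p$ be the quadratic polynomial with Hessian $A(x,2r)$ that agrees with $u$ to first order at $x$.
By Lemma \ref{lem:approx}$(i)$, $|u-p|\leq C\eta(x,2r)r^2$ in $B_{2r}(x)$.
By \eqref{eq:Mslow} and \eqref{eq:eigen}, two eigenvalues of $D^2p$ exceed $c\tau$.
Theorem \ref{thm:stability}, rescaled to $B_{2r}(x)$, gives
$$\Theta(x,r)\,\tau\leq C\sqrt{1+\Sigma_j}.$$
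If instead $W_j(x,r)<\tau_0$ then $\Theta W_j\leq C$. Hence $\Sigma_j\leq C\sqrt{1+\Sigma_j}$, which proves the claim.

Now let $x\in B_{1/2}$ and $r\leq1/4$. Since $M(x,r)\leq C\log(1/r)$, we have $W_j(x,r)\geq c(1+M(x,r))$ for large $j$.
The conclusion follows from \eqref{eq:etaSigma} if $W_j(x,r)\geq\tau_0$, and from $\eta\leq C$ otherwise.
\end{proof}

\begin{cor}\label{cor:sqrt}
For $x\in B_{1/2}$ and $0<r\leq1/4$,
\begin{equation}\label{eq:step}
0\leq M(x,r/2)-M(x,r)\leq\frac{C}{1+M(x,r)}.
\end{equation}
Consequently, $M(x,r/2)^2\leq M(x,r)^2+C$ and $M(x,r)^2\leq C\log(1/r)$.
\end{cor}

\begin{proof}
The difference in \eqref{eq:step} is at most $C\Theta(x,r)\leq C\eta(x,r)$. Also, $M(x,r)\leq C$ for $r\geq1/8$.
\end{proof}

\section{Proof of Theorem \ref{thm:point}}\label{Section:point}

By Lemma \ref{lem:basic}$(iii)$ and scaling, we may assume that $n=4$, that $x_0=0$, and that $u$ is a local minimizer in $B_8$.
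So $u(0)=0$ and $\nabla u(0)=0$. We write $A(r)=A(0,r)$ and $M(r)=M(0,r)$.
By Lemma \ref{lem:approx}$(i)$ and Proposition \ref{prop:eta},
\begin{equation}\label{eq:taylor}
\big|u(z)-\tfrac12A(r)z\cdot z\big|\leq\frac{Cr^2}{1+M(r)}\qquad\hbox{for}~|z|\leq r\leq1/4.
\end{equation}
Fix a smooth nonincreasing function $\Psi$ with $\Psi=1$ on $(-\infty,1/2]$ and $\Psi=0$ on $[1,\infty)$.

\subsection{Preliminary lemmas}

\begin{lem}\label{lem:finite}
If $M(0+)<\infty$ then $\Delta u(0)\leq0$.
\end{lem}

\begin{proof}
In this case $A(r)$ converges to a matrix $A_0$ with $\tr A_0=\Delta u(0)$.
Also $\Theta(0,r)\leq C\int_{B_r}N\,d\mu\to0$, so $\eta_0(0,r)\to0$.
By Lemma \ref{lem:approx}$(i)$, $|\nabla u_r(z)|\leq C|z|$.
Together with Lemma \ref{lem:approx}$(ii)$, this shows that $u_r\to p(z)=\frac12A_0z\cdot z$ locally uniformly.
The measures $-\Delta^2u_r$ tend to zero on compact sets. Thus the first inequality in \eqref{eq:layers} and Fatou's lemma give
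$$|\{0<p<\psi\}|\leq\|\Delta\psi\|_{L^2}^2\qquad\hbox{for all}~0\leq\psi\in C_c^\infty(\R^4).$$
Take $\psi=\Psi(\ell^{-1}\log|z|)$ with $\ell\geq1$. In $\R^4$ the right hand side is at most $C/\ell$.
Letting $\ell\to\infty$, we find that $\{0<p<1\}$ is empty. Hence $A_0\leq0$.
\end{proof}

When $M$ is unbounded, the fact that $u$ vanishes on $\supp\mu$ constrains the shape of $A(r)$.

\begin{lem}\label{lem:conserved}
For $0<r\leq1/4$ we have $\big|2|A(r)|^2-(\tr A(r))^2\big|\leq C\log(2+M(r))$.
\end{lem}

\begin{proof}
Let $A=A(r)$, $M=M(r)$, $A'=A(r/2)-A$ and $M'=M(r/2)-M$.
Then $\tr A'=M'$ and $|A'|\leq CM'\leq C/(1+M)$, by \eqref{eq:step}.
If $y\in\supp\mu$ and $r/2\leq|y|<r$, then $|A\hat y\cdot\hat y|\leq C/(1+M)$ by \eqref{eq:taylor}.
By \eqref{eq:K},
$$2\tr(AA')=\int_{r/2\leq|y|<r}N(y)\big(\tr A-2A\hat y\cdot\hat y\big)\,d\mu(y)=M'\tr A+O\Big(\frac{M'}{1+M}\Big).$$
Hence $2|A|^2$ and $(\tr A)^2$ both increase by $2M'\tr A+O(M'/(1+M))$ when $r$ is halved.
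Since $M'\leq C$, the sum of the errors over the dyadic scales above $r$ is at most $C\log(2+M(r))$.
\end{proof}

\begin{lem}\label{lem:dichotomy}
Let $\tau=M(r)$ be large, and let $\lambda_1\geq\cdots\geq\lambda_4$ be the eigenvalues of $A(r)$. Set
$$\beta=\max\{\tau|\lambda_3|,~\tau|\lambda_4|,~\log^2\tau\},\qquad b=\beta/\tau.$$
Then $\lambda_1\approx\lambda_2\approx\tau$ and $\beta\leq C\tau^2$. If $\beta>\log^2\tau$ then $\lambda_3\approx-\lambda_4\approx b$.
\end{lem}

\begin{proof}
The first assertions follow from \eqref{eq:eigen}. Let $P=\lambda_1+\lambda_2\approx\tau$ and $Q=\lambda_3+\lambda_4$.
Lemma \ref{lem:conserved} reads
\begin{equation}\label{eq:PQ}
(\lambda_1-\lambda_2)^2+(\lambda_3-\lambda_4)^2-2PQ=O(\log\tau).
\end{equation}
In particular, $Q\geq-C\tau^{-1}\log\tau$.
Assume that $\beta>\log^2\tau$. Then $b=\max\{|\lambda_3|,|\lambda_4|\}$ and $Q\geq-b/2$, so that $\lambda_3\geq b/2$.

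It remains to rule out $\lambda_4\geq-\lambda_3/4$. In that case $Q\geq3b/8$.
Since $2+2s^2\leq3(1+s)$ for $-1/4\leq s\leq1$, we also have
$$Q^2+(\lambda_3-\lambda_4)^2=2\lambda_3^2+2\lambda_4^2\leq3\lambda_3Q\leq\tfrac32PQ.$$
By \eqref{eq:eigen}, $2\lambda_1\leq P+Q+C$, that is, $0\leq\lambda_1-\lambda_2\leq Q+C$.
Then \eqref{eq:PQ} gives $\frac12PQ\leq CQ+C\log\tau$. Hence $Q\leq C\tau^{-1}\log\tau$, which contradicts $Q\geq3b/8$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:point}}

By Lemma \ref{lem:finite}, it suffices to show that $M(0+)=\infty$ is impossible.
Suppose that it holds. Fix $r$ so small that $\tau=M(r)$ is as large as needed below. No constant will depend on $r$.
Choose coordinates in which $A=A(r)=\diag(\lambda_1,\ldots,\lambda_4)$, and let $p(z)=\frac12Az\cdot z$.
With $\beta$ and $b$ as in Lemma \ref{lem:dichotomy}, we set
\begin{align*}
&\textbf{Case A:}\quad k=3,\quad L=\beta^{2/3},&&\hbox{if}~\beta>\log^2\tau;\\
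&\textbf{Case B:}\quad k=2,\quad L=\log^3\tau,&&\hbox{if}~\beta=\log^2\tau.
\end{align*}
In both cases $(\log\tau)^{4/3}\leq L\leq C\tau^{4/3}$. We write $z=(x,y)\in\R^k\times\R^{4-k}$ and put $R=e^{2L}$.

\medskip

\noindent\textbf{Step 1. Averaging.} We claim that there is $U\in C^\infty(\R^4)$ with $U(0)=0$, $\nabla U(0)=0$ and
\begin{equation}\label{eq:U}
|D^2U-A|\leq\delta:=CL/\tau\quad\hbox{in}~\R^4,\qquad|U-u_r|\leq e^{-15L}\quad\hbox{in}~B_R.
\end{equation}

By Corollary \ref{cor:sqrt}, $\log(1/r)\geq c\tau^2$, which is much larger than $L$. So $4rR\leq1/4$.
The same corollary gives $M(4rR)^2\geq\tau^2-CL\geq\tau^2/4$.
Let $\sigma=e^{-20L}$. By \eqref{eq:Mslow}, Proposition \ref{prop:eta} and Lemma \ref{lem:approx}$(iii)$,
$$\eta(z,t)\leq C/\tau,\qquad|A(z,t)-A|\leq CL/\tau\qquad\hbox{for}~|z|\leq4rR,~r\sigma\leq t\leq4rR.$$
Let $W$ be the convolution of $u_r-p$ with a standard mollifier supported in $B_\sigma$.
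By Lemma \ref{lem:approx}$(ii)$, $|D^2W|\leq CL/\tau$ in $B_{2R}$.
By Lemma \ref{lem:approx}$(i)$, $|\nabla(u_r-p)|\leq CtL/\tau$ in $B_t$ for $\sigma\leq t\leq4R$.
Since $L/\tau\leq R$, it follows that
$$\|W-(u_r-p)\|_{L^\infty(B_R)}+|W(0)|+R|\nabla W(0)|\leq C\sigma R^2=Ce^{-16L}.$$
Take $\chi\in C_c^\infty(B_2)$ with $\chi=1$ in $B_1$. Then $U=p+\chi(z/R)(W-W(0)-\nabla W(0)\cdot z)$ proves the claim.

In Case A, $\delta=Cb\beta^{-1/3}$, and in Case B, $\delta=C\tau^{-1}\log^3\tau$.
So in both cases $\delta/\lambda_k$ is as small as we wish. Moreover, $|\lambda_i|\leq C\lambda_k$ for $i>k$. Therefore
\begin{equation}\label{eq:coercive}
U(x,y)\geq\tfrac14\lambda_k|x|^2-C\lambda_k|y|^2.
\end{equation}
Lemma \ref{lem:slices} applies to each function $U(\cdot,y)$. We denote by $w(y)$ and $S_y$ the corresponding minimum and second difference, with $S_y(0)=0$.

\medskip

\noindent\textbf{Step 2. Test functions.} By \eqref{eq:coercive}, there is $C_0\geq1$ such that, for every $\vep>0$,
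\begin{equation}\label{eq:cone}
\{U\leq2\vep\}\subset\big\{|x|\leq C_0\max\{|y|,\sqrt{\vep/\lambda_k}\}\big\}.
\end{equation}
Fix a function $G$, homogeneous of degree one and smooth off the origin, such that $c|z|\leq G(z)\leq|z|$,
and $G(x,y)=|y|$ when $|x|\leq C_0|y|$. We consider
$$\psi(z)=\Psi\Big(\frac1\ell\log\frac{G(z)}{\rho}\Big),\qquad\hbox{where}\quad(\rho,\ell)=(1,L)\quad\hbox{or}\quad(\rho,\ell)=(e^L,1).$$
Then $\psi\in C_c^\infty(B_R)$. Also, $\Delta\psi$ is supported in $\{\rho\leq|z|\leq C\rho e^\ell\}$, where $|\Delta\psi|\leq C\ell^{-1}|z|^{-2}$.
As the dimension is four, $\|\Delta\psi\|_{L^2}^2\leq C/\ell$. Let $c_0=(2C_0)^{-2}$. We claim that
\begin{equation}\label{eq:second}
\int S_y\big(\vep\psi(0,y)\big)\,dy\leq\frac{C\vep^2}{\ell}\qquad\hbox{whenever}\quad\frac1\tau\leq\vep\leq c_0\lambda_k\rho^2.
\end{equation}

Indeed, \eqref{eq:layers} for $u_r$ gives
\begin{equation}\label{eq:difference}
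|\{0<u_r\leq\vep\psi\}|-|\{-\vep\psi<u_r\leq0\}|\leq C\vep^2/\ell.
\end{equation}
By \eqref{eq:cone}, at each point of $\{U\leq2\vep\}$ either $G=|y|$ or $|z|\leq\rho$. In both situations $\psi(x,y)=\psi(0,y)$.
Hence the left hand side of \eqref{eq:second} equals the left hand side of \eqref{eq:difference} with $U$ in place of $u_r$.
By \eqref{eq:U}, this replacement only affects points of $B_R$ at which $U$ is within $e^{-15L}$ of $0$ or of $\pm\vep\psi(0,y)$.
By Corollary \ref{cor:layer}, these points have total volume at most $CR^2e^{-15L}\leq e^{-10L}\leq\vep^2/\ell$. This proves \eqref{eq:second}.

\medskip

\noindent\textbf{Step 3. Case A is impossible.} Take $(\rho,\ell)=(1,L)$ and $\vep=c_0\lambda_3\approx b$.
Since $\lambda_4+\delta<0$, \eqref{eq:U} and \eqref{eq:coercive} give
$$-Cby^2\leq w(y)\leq U(0,y)\leq0.$$
For $1\leq|y|\leq e^{L/2}$ we have $\psi(0,y)=1$. So, by Lemma \ref{lem:slices}$(ii)$,
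$$S_y(\vep\psi(0,y))\geq\frac{c\,\vep^2}{(\tau^2b)^{1/2}(by^2)^{1/2}}=\frac{c\,\vep^2}{\beta|y|}.$$
For all other $y$, $S_y\geq0$. Thus \eqref{eq:second} yields $L/\beta\leq C/L$, that is, $\beta^{1/3}\leq C$. This is false for large $\tau$.

\medskip

\noindent\textbf{Step 4. Case B is impossible.} By Lemma \ref{lem:slices}$(i)$ and \eqref{eq:second}, with $s(y)=\vep\psi(0,y)$,
\begin{equation}\label{eq:caseB}
\int(s-|w|)^+\,dy\leq\frac{C\tau\vep^2}{\ell}+\frac{CL}{\tau^2}\int_{\{s>0\}}\frac{s^2}{s+|w|}\,dy.
\end{equation}
We first control the last integral. Let $\psi_1$ be the test function with $(\rho,\ell)=(e^L,1)$, and define
$$\gamma(t)=t^{-2}\int\big(t\psi_1(0,y)-|w(y)|\big)^+\,dy,\qquad\gamma^*=\sup_{t\geq1/\tau}\gamma(t).$$
Clearly $\gamma(t)\leq Ce^{2L}/t$, so $\gamma^*<\infty$. A direct computation shows that
$$\frac{s^2}{s+a}\leq2\int_1^\infty(ts-a)^+\,\frac{dt}{t^3}\qquad\hbox{for}~s>0,~a\geq0.$$
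Both of our test functions satisfy $\psi\leq\psi_1$. Hence, for either of them and for $\vep\geq1/\tau$,
\begin{equation}\label{eq:error}
\int_{\{s>0\}}\frac{s^2}{s+|w|}\,dy\leq2\vep^2\int_\vep^\infty\gamma(t)\,\frac{dt}{t}\leq C\vep^2(L\gamma^*+1).
\end{equation}
Apply \eqref{eq:caseB} with $\psi_1$ and $1/\tau\leq\vep\leq e^{2L}$, and recall that $\gamma(t)\leq C$ for $t\geq e^{2L}$. We get
$$\gamma^*\leq C\tau+CL^2\tau^{-2}\gamma^*,\qquad\hbox{and so}\qquad\gamma^*\leq C\tau.$$

Next, we have $|w(y)|\leq C_1b$ for $|y|\leq1$, with $C_1\geq1$. To see this, note that $|\nabla_xU(0,y)|\leq\delta$,
so the minimum of $U(\cdot,y)$ is attained in $\{|x|\leq1\}$. In $B_2$ we have $|U-p|\leq C/\tau$,
by \eqref{eq:U}, \eqref{eq:taylor} at radius $2r$, and $|A(2r)-A|\leq C/\tau$. Finally, $|\min_xp(x,y)|\leq b$.

Now apply \eqref{eq:caseB} and \eqref{eq:error} with $(\rho,\ell)=(1,L)$ and $\vep=2C_1b$.
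This value is allowed, since $1/\tau\leq\vep\leq c_0\lambda_2$. We obtain
$$\frac\pi2\,\vep\leq C\tau\vep^2\Big(\frac1L+\frac{L^2}{\tau^2}\Big).$$
But $\tau\vep=2C_1\log^2\tau$ and $L=\log^3\tau$, so this is false for large $\tau$. \qed

\section{Proof of Theorem \ref{thm:main}}\label{Section:main}

We need regularity for transmission problems with a fixed interface.
A function is \emph{piecewise} $C^{j,\alpha}$ if it is $C^{j,\alpha}$ up to the interface from each side.

\begin{thm}[Fixed interface]\label{thm:fixed}
Let $j\geq1$, $0<\alpha<1$, and let $\Gamma$ be a $C^{j,\alpha}$ hypersurface near a point $x_0\in\Gamma$.
Let $\Delta v=f+g\,dH^{n-1}|_\Gamma$ in the sense of distributions, where $0\leq g\in C^{j-1,\alpha}(\Gamma)$.
Assume that $f=0$ if $j=1$, and that $f$ is piecewise $C^{j-2,\alpha}$ if $j\geq2$.
Then $v$ is continuous and piecewise $C^{j,\alpha}$ near $x_0$.
\end{thm}

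For $j=1$ this is \cite[Theorem 1.1]{CSS}, localized by cutting off $g$, completing $\Gamma$ to a closed hypersurface and subtracting a harmonic function.
For $j\geq2$ it is the classical Schauder estimate for diffraction problems, see \cite{LU}.

\begin{proof}[Proof of Theorem \ref{thm:main}]
For $(ii)$, a covering argument reduces us to the setting of Section \ref{Section:basic}, with $x\in B_{1/2}$ and $r=|x-y|\leq1/4$.
By Lemma \ref{lem:approx}$(i)$, \eqref{eq:eigen} and Corollary \ref{cor:sqrt},
$$|\nabla u(x)-\nabla u(y)|\leq Cr(1+M(x,r))\leq Cr\sqrt{\log(1/r)}.$$

We turn to $(i)$. Given $0\leq f\in L^2(\Omega)$, let $\varphi\in H^2(\Omega)\cap H_0^1(\Omega)$ solve $\Delta\varphi=f$.
Then $\varphi\leq0$, so $\{u+t\varphi>0\}\subset\{u>0\}$ for $t>0$.
Letting $t\to0$ in $J(u+t\varphi)\geq J(u)$ gives $\int f\Delta u\geq0$.
Thus the superharmonic function $\Delta u$ is nonnegative. It is then either positive everywhere or identically zero.

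Suppose that $\Delta u\equiv0$. We claim that $\Gamma$ is empty. If not, since $u\not\equiv0$ is harmonic, it changes sign in some ball $B\subset\subset\Omega$.
Consider parallel segments in $B$ that join a small ball where $u<0$ to a small ball where $u>0$.
As $u$ is Lipschitz in $B$, they show that $|B\cap\{0<u\leq t\}|\geq ct$ for small $t$. This contradicts \eqref{eq:layers}, because $\Delta^2u=0$.

Suppose now that $\Delta u>0$. By Theorem \ref{thm:point}, $\nabla u\neq0$ on $\Gamma$.
By $(ii)$, $\Gamma$ is a $C^{1,\alpha}$ hypersurface and $g=1/(2|\nabla u|)$ is $C^{0,\alpha}$ on $\Gamma$, for any $0<\alpha<1$.
Theorem \ref{thm:fixed} and \eqref{eq:EL} show that $\Delta u$ is locally Lipschitz. Hence $u\in C^{2,\alpha}_{\rm loc}(\Omega)$.

Assume that $u$ is piecewise $C^{j,\alpha}$ for some $j\geq2$. Then $\Gamma\in C^{j,\alpha}$ and $g\in C^{j-1,\alpha}$,
so $\Delta u$ is piecewise $C^{j,\alpha}$. Each derivative $\partial_iu$ solves $\Delta\partial_iu=\partial_i\Delta u$, with no singular part.
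By Theorem \ref{thm:fixed} it is piecewise $C^{j,\alpha}$, so $u$ is piecewise $C^{j+1,\alpha}$.
By induction, $\Gamma$ is smooth and $u$ is piecewise smooth. Since $u\in C^2$, we get $u\in C^{2,1}_{\rm loc}(\Omega)$.
The normal derivative of $\Delta u$ has a jump of size $g>0$ across $\Gamma$, so $u$ is not $C^3$ there.
\end{proof}

\section{Proof of Theorem \ref{thm:example}}\label{Section:example}

We construct a singular solution of \eqref{eq:EL} and then prove that it minimizes $J$.
In this section $n\geq5$, $\Lambda$ is a large parameter, and constants depend only on $n$.

Write $x=(x',x_n)$, $r=|x|$ and $|x_n|=r\cos\theta$, with $0\leq\theta\leq\pi/2$.
Let $\sigma_{r,\theta}$ be the uniform probability measure on the set of points with given $(r,\theta)$.
For $0<\theta<\pi/2$, this set is a pair of $(n-2)$-dimensional spheres.
Let $I=[\theta_-,\theta_+]$, where $\tan^2\theta_-=1/(2n)$ and $\tan^2\theta_+=2n$.
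Let $\mathcal K$ be the set of continuous maps $(\vartheta,m):(0,1]\to I\times[0,1]$.
It is a closed convex subset of $C((0,1];\R^2)$, with the topology of locally uniform convergence.

To each $(\vartheta,m)\in\mathcal K$ we associate
\begin{equation}\label{eq:ansatz}
\mu=\int_0^1m(r)\,r^{n-3}\sigma_{r,\vartheta(r)}\,dr,\qquad u=\Lambda q+E*\mu+h,
\end{equation}
where $q(x)=\frac12(|x'|^2-(n-1)x_n^2)$. Here $h$ is the biharmonic function in $B_1$ determined by the conditions
$$\Delta u=0\quad\hbox{on}~\partial B_1,\qquad u-\Lambda q~\hbox{is constant on}~\partial B_1,\qquad u(0)=0.$$
By symmetry, $u$ depends only on $(r,\theta)$, and
$$A(r):=\Lambda D^2q+\int_{|y|\geq r}K\,d\mu=\diag(a(r),\ldots,a(r),-b(r)).$$
Denote by a dot the derivative with respect to $\log(1/r)$. By \eqref{eq:K},
\begin{equation}\label{eq:ode}
\dot a=\frac{c_n}2\,m\Big(1-\frac{n-2}{n-1}\sin^2\vartheta\Big),\qquad\dot b=\frac{c_n}2\,m\big((n-2)\cos^2\vartheta-1\big),
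\end{equation}
with $a(1)=\Lambda$ and $b(1)=(n-1)\Lambda$. In particular, $cm\leq\dot a\leq Cm$ and $a\geq\Lambda$.

\subsection{Preliminary lemmas}

\begin{lem}\label{lem:ansatz}
We have $u\in C^1(\overline{B_1})\cap H^2(B_1)$ and
\begin{equation}\label{eq:close}
|D^2u(x)-A(r)|+r^{-1}|\nabla u(x)-A(r)x|+r^{-2}\big|u(x)-\tfrac12A(r)x\cdot x\big|\leq C.
\end{equation}
For fixed $\Lambda$ and $0<\rho<1$, the norm of $u$ in $C^{2,1/2}(\overline{B_1}\setminus B_\rho)$ is bounded uniformly over $\mathcal K$.
\end{lem}

\begin{proof}
From \eqref{eq:ansatz}, $\mu(B_t)\leq Ct^{n-2}$, and $\mu(B_t(x))\leq Ct^{n-1}/|x|$ for $t\leq|x|/2$.
As in Lemma \ref{lem:approx}, $E*\mu\in C^1(\R^n)$.
After rescaling, Lemma \ref{lem:potential} applies to the part of $\mu$ in $\{r/4<|y|<4r\}$.
The inner and outer parts generate functions that are smooth near $\partial B_r$, and they are controlled by
$$r^{2-n}\mu(B_{4r})\leq C,\qquad r\int_{|y|\geq4r}|y|^{1-n}\,d\mu\leq C.$$
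Hence $E*\mu$ is bounded in $C^{2,1/2}$ on compact subsets of $\R^n\setminus\{0\}$, and
$$\Big|K*\mu(x)-\int_{|y|\geq r}K\,d\mu\Big|\leq C.$$
The harmonic function $\Delta h$ has boundary values $-N*\mu$, so it is bounded in $C^{0,1/2}(\overline{B_1})$.
The boundary values of $h$ are those of $-E*\mu$, up to a constant, and $h(0)=-E*\mu(0)$.
By the global Schauder estimates \cite{GT}, $\|h\|_{C^{2,1/2}(\overline{B_1})}\leq C$.
This gives the last assertion and the bound for $D^2u-A(r)$.
The other two bounds follow by integration along rays, since $u(0)=0$, $\nabla u(0)=0$ by symmetry,
and $|A(t)-A(r)|\leq C\log(r/t)$ for $t<r$.
\end{proof}

By \eqref{eq:close}, we can write $u=r^2f(r,\theta)$, where
\begin{equation}\label{eq:f}
f=\tfrac12(a\sin^2\theta-b\cos^2\theta)+f_1,\qquad|f_1|+|\partial_\theta f_1|+|\partial_\theta^2f_1|\leq C.
\end{equation}

\begin{lem}\label{lem:fixed}
For large $\Lambda$ there is $(\vartheta,m)\in\mathcal K$ such that $a/n\leq b\leq na$ and the following hold for $0<r\leq1$.
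\begin{enumerate}[$(i)$]
\item $f\leq-ca$ on $[0,\theta_-]$ and $f\geq ca$ on $[\theta_+,\pi/2]$. On $I$, $f_\theta\approx a$ and $|f_{\theta\theta}|\leq Ca$.
\item $\vartheta(r)$ is the unique zero of $f(r,\cdot)$, and
$$m(r)=|\mathbb S^{n-2}|\,\frac{\sin^{n-2}\vartheta(r)}{f_\theta(r,\vartheta(r))}.$$
\end{enumerate}
\end{lem}

\begin{proof}
Given any $(\vartheta,m)\in\mathcal K$, let $\tilde b=\min\{\max\{b,a/n\},na\}$, and define $\tilde f$ by \eqref{eq:f} with $\tilde b$ in place of $b$.
Since $a\geq\Lambda$ is large, $\tilde f$ satisfies $(i)$. Define $(\tilde\vartheta,\tilde m)$ from $\tilde f$ as in $(ii)$. Then
\begin{equation}\label{eq:angle}
\tan^2\tilde\vartheta=\tilde b/a+O(1/\Lambda),\qquad\tilde m\approx1/a.
\end{equation}
So $(\vartheta,m)\mapsto(\tilde\vartheta,\tilde m)$ maps $\mathcal K$ into itself.
For $r\geq\rho>0$, the functions $a$, $\tilde b$, $f_1$ and $\partial_\theta f_1$ are Lipschitz uniformly over $\mathcal K$.
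Hence the image of the map is relatively compact.

The map is also continuous. Indeed, convergence in $\mathcal K$ implies weak convergence of $\mu$ and locally uniform convergence of $a$ and $b$.
The functions $E*\mu$ are uniformly Lipschitz, so they converge locally uniformly.
By the $C^{2,1/2}$ bounds in Lemma \ref{lem:ansatz} and its proof, the functions $u$ converge in $C^2(\overline{B_1}\setminus B_\rho)$.
The Schauder--Tychonoff theorem now provides a fixed point.

It remains to see that $\tilde b=b$ at the fixed point. At $r=1$ we have $b/a=n-1$.
Wherever $b\geq na$, \eqref{eq:angle} gives $\cos^2\vartheta=\frac1{n+1}+O(1/\Lambda)$, and so $\dot b<0<n\dot a$ by \eqref{eq:ode}.
Wherever $b\leq a/n$, we have $\cos^2\vartheta=\frac n{n+1}+O(1/\Lambda)$, and so $\dot b>c_nm/2>\dot a/n$.
Hence $b/a$ never leaves $[1/n,n]$ as $r$ decreases.
\end{proof}

\subsection{Proof of Theorem \ref{thm:example}}

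Let $u$ be given by Lemma \ref{lem:fixed}. Let $u_0$ be the harmonic polynomial $\Lambda q+\hbox{const}$ that agrees with $u$ on $\partial B_1$.
By \eqref{eq:ode} and \eqref{eq:angle}, $\dot a\approx1/a$. Thus
$$a(r)^2\approx\Lambda^2+\log(1/r),\qquad b\approx a,\qquad\tr A(r)=c_n\int_r^1m(t)\,\frac{dt}t\approx a(r)-\Lambda.$$
Together with \eqref{eq:close}, this gives the stated behavior of $\nabla u$ and $\Delta u$.
The description of $\Gamma$ and of $\{u<0\}$ follows from Lemma \ref{lem:fixed}. It is then enough to prove that, for large $\Lambda$,
\begin{equation}\label{eq:strict}
J(u+\varphi)\geq J(u)+\frac12\int_{B_1}(\Delta\varphi)^2\,dx\qquad\hbox{for all}~\varphi\in H^2(B_1)\cap H^1_0(B_1).
\end{equation}

Assume first that $\varphi\in C^\infty(\overline{B_1})$. Since $\Delta u$ is the Green potential of $\mu$ in $B_1$,
we have $\int\Delta u\,\Delta\varphi=-\int\varphi\,d\mu$. Therefore $J(u+\varphi)-J(u)=\int(\Delta\varphi)^2+\mathcal R$, where
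$$\mathcal R=|\{u+\varphi>0\}|-|\{u>0\}|-2\int\varphi\,d\mu.$$
We compute $\mathcal R$ along the arcs $\theta\mapsto(r\omega\sin\theta,\pm r\cos\theta)$, $\omega\in\mathbb S^{n-2}$.
On each arc, let $g(\theta)=\varphi/r^2$ and $\varrho(\theta)=\sin^{n-2}\theta$. By Lemma \ref{lem:fixed}$(ii)$,
$$\mathcal R=\sum_\pm\int_0^1\int_{\mathbb S^{n-2}}(\mathcal R_1+\mathcal R_2)\,d\omega\,r^{n-1}dr,$$
where
\begin{align*}
\mathcal R_1&=\int_I\big(\chi_{\{f+g>0\}}-\chi_{\{f>0\}}\big)\varrho\,d\theta-\frac{g(\vartheta)\varrho(\vartheta)}{f_\theta(\vartheta)},\\
\mathcal R_2&=\int_{[0,\pi/2]\setminus I}\big(\chi_{\{f+g>0\}}-\chi_{\{f>0\}}\big)\varrho\,d\theta.
\end{align*}
Outside $I$ we have $|f|\geq ca$, so $|\mathcal R_2|\leq Ca^{-2}\int g^2\varrho\,d\theta$.

Let $\xi=\|g\|_{C^1(I)}/a$. We claim that $|\mathcal R_1|\leq C\xi^2$.
If $\xi$ is larger than a small constant, this is clear, because $|\mathcal R_1|\leq C(1+\xi)$.
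Otherwise, by Lemma \ref{lem:fixed}$(i)$, $f+g$ is increasing on $I$ and has exactly one zero $\vartheta'$ there, with $|\vartheta'-\vartheta|\leq C\xi$.
By Taylor's formula,
$$0=f_\theta(\vartheta)(\vartheta'-\vartheta)+g(\vartheta)+O(a\xi^2).$$
The integral in $\mathcal R_1$ equals $\varrho(\vartheta)(\vartheta-\vartheta')+O(\xi^2)$, and the claim follows.

Now $\|g\|_{C^1(I)}\leq C\|g\|_{H^2(I)}$, $a\geq\Lambda$, and $\varrho\geq c$ on $I$. Integrating over all arcs, we obtain
$$|\mathcal R|\leq\frac{C}{\Lambda^2}\int_{B_1}\Big(\frac{\varphi^2}{|x|^4}+\frac{|\nabla\varphi|^2}{|x|^2}+|D^2\varphi|^2\Big)\,dx
\leq\frac C{\Lambda^2}\int_{B_1}(\Delta\varphi)^2\,dx.$$
The last inequality is \eqref{eq:hardy}, which requires $n\geq5$. This proves \eqref{eq:strict} for smooth $\varphi$.

For general $\varphi$, let $\varphi_t=\varphi-t(1-|x|^2)$. For all but countably many $t>0$, the set $\{u+\varphi_t=0\}$ has measure zero.
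For such $t$, the functional $J$ is continuous at $u+\varphi_t$ in the $H^2$ norm, so \eqref{eq:strict} holds for $\varphi_t$ by density.
As $t\downarrow0$, the sets $\{u+\varphi_t>0\}$ increase to $\{u+\varphi>0\}$, and \eqref{eq:strict} follows. \qed

\begin{rem}[The singular set]
By Lemma \ref{lem:basic}$(iii)$, the five dimensional example yields local minimizers in $\R^n$ whose free boundaries are singular on a set of dimension $n-5$.
We do not know whether this is the largest possible dimension for minimizers.
\end{rem}

\begin{rem}[Positive boundary data]
The datum in Theorem \ref{thm:example} changes sign. Theorem \ref{thm:main} applies to all data,
but we have not constructed a minimizer with unbounded Hessian and $u_0>0$ on $\partial\Omega$.
\end{rem}

\section{Appendix}\label{Section:appendix}

The first estimate is proved in the same way as the Log-Lipschitz bound in \cite[Section 2]{CSS}.

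\begin{lem}\label{lem:potential}
Let $\nu\geq0$ be a measure supported in $\overline{B_4}$ such that $\nu(B_t(x))\leq t^{n-1}$ for all $x$ and $t$.
Then $\|K*\nu\|_{C^{0,1/2}(\R^n)}\leq C(n)$.
\end{lem}

\begin{proof}
Summing over dyadic annuli gives $\int_{B_t(x)}|K(x-y)|\,d\nu(y)\leq Ct$. Since $\nu$ has bounded mass, $K*\nu$ is bounded.
Let $t=|x_1-x_2|\leq1/2$. The part of $\nu$ in $B_{2t}(x_1)$ contributes at most $Ct$ to $|K*\nu(x_1)-K*\nu(x_2)|$.
The rest contributes at most
$$Ct\int_{|y-x_1|\geq2t}|y-x_1|^{1-n}\,d\nu(y)\leq Ct\log(1/t).\qedhere$$
\end{proof}

The second one is the inequality
\begin{equation}\label{eq:hardy}
\int_{B_1}\Big(\frac{\varphi^2}{|x|^4}+\frac{|\nabla\varphi|^2}{|x|^2}+|D^2\varphi|^2\Big)\,dx\leq C(n)\int_{B_1}(\Delta\varphi)^2\,dx,
\end{equation}
valid for $n\geq5$ and $\varphi\in H^2(B_1)\cap H^1_0(B_1)$.
By \cite{GT}, $\varphi$ extends to a compactly supported function $\phi$ with $\|\phi\|_{H^2(\R^n)}\leq C\|\Delta\varphi\|_{L^2(B_1)}$.
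Hardy's inequality states that
$$\int_{\R^n}\frac{v^2}{|x|^{2j}}\,dx\leq\frac{4}{(n-2j)^2}\int_{\R^n}\frac{|\nabla v|^2}{|x|^{2j-2}}\,dx\qquad\hbox{for}~n>2j.$$
Applying it with $j=2$ to $\phi$, and with $j=1$ to the derivatives of $\phi$, we get \eqref{eq:hardy}.

\end{document}
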